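\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\ds}{\partial_\sigma}
\newcommand{\us}{\underline{\sigma}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}

\title[]{Collisions of smooth counter-rotating vortex filament pairs for every circulation ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Klein--Majda--Damodaran system for two almost parallel vortex filaments with the same core parameter. The computations in \cite{KMD} indicate that collapse occurs for every negative ratio of the circulations. The collisions constructed in \cite{BFM1,BFM2} for such pairs concern the ratio $-1$, and the filaments have a corner at all times. We prove that for every negative ratio there are smooth filaments which collide in finite time. When the ratio differs from $-1$, they are $H^\infty$ perturbations of any given straight pair, their slopes stay bounded, and they meet at a single point. For a collision at $t=0$ their distance is equivalent to $\sqrt{|\Gamma_1+\Gamma_2|\,|t|}\,/\,|\log|t||$.
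\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article is about the possibility for two smooth vortex filaments rotating in opposite directions to touch in finite time. Such pairs are unstable, as was found by Crow \cite{Cr}, and their collision is regarded as the first stage of vortex reconnection.

We first recall the model and what has been proved about it. It is due to Klein, Majda and Damodaran \cite{KMD} and, for antiparallel pairs, to Zakharov \cite{Z1,Z2}. The $j$th filament is the graph over the vertical axis of a function $\Psi_j(t,\cdot):\R\to\C$, and
\begin{equation}\label{KMD}
i\partial_t\Psi_j+\alpha_j\Gamma_j\ds^2\Psi_j+\sum_{k\neq j}\Gamma_k\frac{\Psi_j-\Psi_k}{|\Psi_j-\Psi_k|^2}=0,\quad 1\le j\le N.
\end{equation}
The numbers $\Gamma_j\ne0$ are the circulations and the $\alpha_j>0$ describe the cores. The solutions $z_j(t)$ independent of $\sigma$ are straight filaments, which move like point vortices. We only consider $N=2$ and $\alpha_1=\alpha_2$.

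\medskip

In this setting it was shown in \cite{KMD} that the straight pair is linearly stable if $\Gamma_2/\Gamma_1>0$ and unstable if $\Gamma_2/\Gamma_1<0$. The simulations in the same paper led to the prediction that finite time collapse takes place for every negative ratio; see also \cite[Chapter 7]{MB}.

Kenig, Ponce and Vega \cite{KPV} solved the Cauchy problem for $H^1$ perturbations of straight filaments, locally in general and globally for small perturbations of a pair with equal circulations. Banica and Miot \cite{BM} obtained global existence for symmetric configurations, and an explicit collision of at least three filaments in a situation where the interaction terms cancel. Lions and Majda \cite{LM} constructed global weak solutions for identical filaments. For identical filaments the system has been derived from the Gross--Pitaevskii equation by Jerrard and Smets \cite{JS}.

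The works closest to ours are those of Banica, Faou and Miot. In \cite{BFM1} they gave an exact collision for $\Gamma_1=-\Gamma_2$ in the modified model $\alpha_1=-\alpha_2$, where $\Psi_1-\Psi_2$ solves a linear equation. For $\alpha_1=\alpha_2$ and $\Gamma_1=-\Gamma_2$ they constructed self-similar solutions with the mirror symmetry $\Psi_2=-\overline{\Psi_1}$. In \cite{BFM2} they turned these into colliding filaments which are parallel at infinity, and they also treated polygonal configurations. The self-similar profiles in both papers have a corner at $\sigma=0$. The filaments are therefore singular before they collide, and the equation holds in the classical sense only for $\sigma\neq0$.

Thus these results leave open whether smooth pairs can collide, and they do not concern negative ratios other than $-1$, for which there is no mirror symmetry and no reduction to a single equation. We prove that smooth pairs collide for every negative ratio. The statements are in Section \S\ref{sec:main}. In Section \S\ref{sec:profile} we find the collision profile, which is a double helix with slowly varying radius and pitch. In Section \S\ref{sec:wkb} we correct it to an approximate solution. In Section \S\ref{sec:exact} we obtain an exact solution near the axis $\sigma=0$, and in Section \S\ref{sec:line} we pass to the whole line.

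\section{Collisions of counter-rotating pairs}\label{sec:main}

Let $\alpha_1=\alpha_2>0$ and $\Gamma_1\Gamma_2<0$. After exchanging the filaments, taking complex conjugates and rescaling $t$ and $\sigma$, we may assume
$$\alpha_1=\alpha_2=1,\qquad \Gamma_1=1,\qquad\Gamma_2=-\gamma,\qquad0<\gamma\le1.$$
For any pair $\Psi=(\Psi_1,\Psi_2)$ we write $\Psi_{12}=\Psi_1-\Psi_2$. The system becomes
\begin{equation}\label{pair}
\cE_j(\Psi):=i\partial_t\Psi_j+\kappa_j\ds^2\Psi_j-\frac{b_j}{\overline{\Psi_{12}}}=0,\qquad j=1,2,
\end{equation}
with $(\kappa_1,\kappa_2)=(1,-\gamma)$ and $(b_1,b_2)=(\gamma,1)$.

\subsection{Case of zero total circulation}

For $\gamma=1$ there is an elementary smooth collision, periodic in $\sigma$, which we record for completeness. The helices
$$\Psi_1=(a+i\dot a)e^{i\sigma},\qquad\Psi_2=(-a+i\dot a)e^{i\sigma},\qquad a=a(t)>0,$$
solve \eqref{pair} if and only if $\ddot a=-a-1/(2a)$. Then $\ddot a\le-\sqrt2$, so their distance $2a$ vanishes in finite time.

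\subsection{Case of nonzero total circulation}

Our main result covers all the other negative ratios. We place the collision at $t=0$.

\begin{theorem}\label{thm}
Let $N=2$, $\alpha_1=\alpha_2>0$, $\Gamma_1\Gamma_2<0$ and $\Gamma_1+\Gamma_2\ne0$. Let $(z_1(t),z_2(t))$ be any straight pair. There exist $T>0$ and a smooth solution $\Psi$ of \eqref{KMD} on $[-T,0)\times\R$, with
$$\Psi_j-z_j\in C([-T,0),H^m(\R))\quad\text{for all }m\in\mathbb N,$$
which has the following properties.
\begin{enumerate}
\item[(i)] $\Psi$ extends continuously to $[-T,0]\times\R$, the slopes $\ds\Psi_j$ are bounded, and $\Psi_1-\Psi_2$ vanishes exactly at $(t,\sigma)=(0,0)$.
\item[(ii)] As $t\to0^-$,
$$\inf_{\sigma\in\R}|\Psi_1-\Psi_2|(t,\sigma)\sim\frac{\sqrt{|\Gamma_1+\Gamma_2|\,|t|}}{|\log|t||}.$$
\item[(iii)] There is $c_*>0$ such that, as $\sigma\to0$,
$$|\Psi_1-\Psi_2|(0,\sigma)\sim\frac{c_*|\sigma|}{\log^2|\sigma|},\qquad|\arg(\Psi_1-\Psi_2)(0,\sigma)|\sim\frac83\,|\log|\sigma||^3 .$$
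\end{enumerate}
\end{theorem}

\begin{remark}
By uniqueness for $H^1$ perturbations, $\Psi$ is the solution of the Cauchy problem with the smooth, disjoint initial filaments $\Psi(-T)$. By (iii), at the collision time the filaments wind around each other infinitely many times on each side of the contact point.
\end{remark}

\begin{remark}
This is an existence result. We do not prove that these collisions are stable, nor that they arise from small perturbations of the straight pair. Because of the logarithms they are not asymptotically self-similar in the sense proposed in \cite{KMD,Z1}.
\end{remark}

The rest of the paper is devoted to the proof, so $0<\gamma<1$ from now on. We use the variables
\begin{equation}\label{var}
\tau=-t,\qquad s=-\log\tau,\qquad x=\sigma/\sqrt\tau .
\end{equation}
Near $\sigma=0$ the pair will rotate with angular velocity $s^2/\tau$, which is large compared to the rate $1/\tau$ of the collapse. This allows a WKB expansion whose leading term solves Whitham's modulation equations \cite{W}, in the spirit of the quasiclassical collapse of Zakharov and Kuznetsov \cite{ZK}. The expansion leaves an error $e^{-cs^2}$. Energy estimates for the linearized flow lose a factor $e^{Cs^3}$, so this error cannot be removed by solving backward from the collision, as is done in \cite{Me} for the nonlinear Schr\"odinger equation.

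We remove it by taking $\sigma$ as the evolution variable. This problem is ill-posed as well, but we shall prove that it has exactly two growing modes, and that once they have become neutral they remain so. This makes it possible to choose Cauchy data on $\sigma=0$ for which the solution stays close to the WKB expansion. Far from the axis the interaction is weak and the solution can be continued in a Gevrey class, where cut-off functions are available. The remaining error is smaller than $e^{-s^4}$, and the backward argument then applies.

A complex valued function of real variables will be called holomorphic on a complex domain if its real and imaginary parts extend holomorphically there. Bounds refer to both extensions. All constants may depend on $\gamma$.

\section{Self-similar modulation of helical pairs}\label{sec:profile}

Let $\kappa_0=(1+\gamma^2)/(1-\gamma)>1$. For real $w,k$ we set $D_j=w+\kappa_jk^2$, $j=0,1,2$, and
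$$R(w,k)=\frac1{D_2}-\frac\gamma{D_1}=(1-\gamma)\frac{D_0}{D_1D_2},\qquad L=\log R\quad\text{where }R>0.$$
When $D_2>0$, system \eqref{pair} has the helical solution
\begin{equation}\label{helix}
\Psi_j=-\frac{b_j}{D_j\sqrt R}\,e^{i(wt-k\sigma)},\qquad\Psi_{12}=\sqrt R\,e^{i(wt-k\sigma)} .
\end{equation}
We have
\begin{equation}\label{Lw}
L_w=\frac1{D_0}-\frac1{D_1}-\frac1{D_2},\qquad L_k=\frac{2\gamma k}R\Big(\frac1{D_1^2}+\frac1{D_2^2}\Big),\qquad2wL_w+kL_k=-2 .
\end{equation}
In particular $L_w\le-1/D_2<0$ when $D_2>0$.

Given $X\in\R$, we write $D_j(p)$, $R(p)$, $L_w(p)$, $L_k(p)$ for the values at the point $(1-Xp/2,\,p)$, and $\ell(p)=\log R(p)$. Thus $\ell'=L_k-\frac X2L_w$. As we shall see in Section \S\ref{sec:wkb}, the modulation equations in self-similar form are
\begin{equation}\label{profile}
w=1-\frac{Xk}2,\qquad\frac d{dX}\Big(\frac X2L_w-L_k\Big)(w,k)=\frac32L_w(w,k).
\end{equation}

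\subsection{The profile}

Put $m=k^2/w\in[0,1/\gamma)$. Then $R=e^{f(m)}/w$, where
$$e^{f(m)}=\frac{(1-\gamma)(1+\kappa_0m)}{(1+m)(1-\gamma m)}.$$
In this section a dot stands for $m\,d/dm$, and $g=\dot f$.

\begin{lemma}\label{lem:g}
For $0<m<1/\gamma$ we have $g>0$, $\dot g>0$ and $2\dot g>g(1-g)$.
\end{lemma}

\begin{proof}
Let $\alpha=m/(1+m)$ and $\beta=1/(1+\kappa_0m)$. Then $g=g_a+g_b$ with $g_a=1-\alpha-\beta>0$ and $g_b=\gamma m/(1-\gamma m)$. A computation gives
$$\dot g=g_a(\beta-\alpha)+g_b(1+g_b),\qquad2\dot g-g(1-g)=g_a(\beta-3\alpha)+g_b(1+2g_a+3g_b).$$
Let $Q=g_a/(\gamma(1+m))$, so that $g_a\alpha=\gamma mQ\le g_bQ$. It is enough to prove $3Q\le1+2g_a$, which also implies $Q<1$. Since $\kappa_0-1=\gamma(1+\gamma)/(1-\gamma)$, we have $(1-\gamma)Q=(1+\gamma)\alpha(1-\alpha)\beta$. Using $6\alpha(1-\alpha)^2\le1$ and $\beta\le1-\alpha$, we get
$$3(1-\gamma)Q\le6\alpha(1-\alpha)\beta\le\frac\beta{1-\alpha}\le\alpha+\beta=1-g_a .$$
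We conclude by adding $3\gamma Q\le3g_a$.
\end{proof}

\begin{prop}\label{prop:profile}
System \eqref{profile} has a real analytic solution on $\R$ with $k$ odd, $D_2>0$, $R\ge1-\gamma$ and $\ell''(k(X))>0$. For $X>0$ we have $k>0$ and $n:=1/w-1>g$. Moreover $dm/dX>0$ for $X>0$, and $w\to0$, $m\to m_\infty<1/\gamma$ as $X\to\infty$.
\end{prop}

\begin{proof}
For $k>0$ we have
\begin{equation}\label{param}
k=\sqrt{mw},\qquad X=\frac{2(1-w)}{k}=\frac{2n}{\sqrt{m(1+n)}} .
\end{equation}
At fixed $X$, $k\partial_kn=n(1+n)$ and $k\partial_k\log m=2+n$. Hence
\begin{equation}\label{ell}
k\ell'(k)=(1+g)n+2g,\qquad k^2\ell''(k)=(1+g)n^2-2g+(2+n)^2\dot g .
\end{equation}
Taking $m$ as the independent variable and inserting \eqref{param}, \eqref{ell} and $L_w=-(1+g)/w$ in \eqref{profile}, we obtain the linear equation
\begin{equation}\label{wode}
(2+g)\dot w=-(1+g+\dot g)+(1+2g-\dot g)w .
\end{equation}
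It has a regular singular point at $m=0$ with exponent $1/2$. So it has a unique solution which is analytic on $[0,1/\gamma)$, and $w=1-g+O(m^2)$. The function $\varphi=1-(1+g)w$ satisfies
$$(2+g)\dot\varphi=(1+2g)\varphi+g^2+\frac{2g+g^2+\varphi}{1+g}\,\dot g .$$
It follows that $\varphi=g^2+O(m^3)$, and that $\dot\varphi>0$ at any positive zero of $\varphi$. Therefore $\varphi>0$ for $m>0$, which means $n>g$ as long as $w>0$.

As long as $0<w<1$, equation \eqref{wode} gives $(2+g)\dot w\le g-\dot g$, so $w+\log(2+g)-\log m$ decreases. Since $g\to\infty$ as $m\to1/\gamma$, the function $w$ has a first zero $m_\infty<1/\gamma$. On $(0,m_\infty)$, Lemma \ref{lem:g} and $n>g$ yield
$$k^2\ell''(k)\ge(2+g)\big((2+g)\dot g-g(1-g)\big)>0,$$
while \eqref{param} and \eqref{wode} yield $\dot X/X=k^2\ell''(k)/(2n(2+g))$. So $X$ increases from $0$ to $\infty$. Near $m=0$, both $X$ and $k$ are odd analytic functions of $\sqrt m$ with nonzero derivative, and at $X=0$ we have $\ell''(0)=2f'(0)>0$. Finally $R=e^f/w\ge e^{f(0)}=1-\gamma$.
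\end{proof}

\subsection{The growing modes}

For fixed $X$ and $k=k(X)$, consider the differential system with constant coefficients
\begin{equation}\label{frozen}
\kappa_ju_j''+i\Big(\frac X2-2\kappa_jk\Big)u_j'=D_j(k)u_j-\frac{b_j}{R(k)}\,\overline{u_{12}},\qquad j=1,2 .
\end{equation}
We write it as $W'=\cA(X)W$ for $W=(u,u')\in\C^4=\R^8$. The real $8\times8$ matrix $\cA(X)$ is analytic in $X$.

\begin{prop}\label{prop:spec}
There is $X_*>0$ such that, counting multiplicities, $\cA(X)$ has exactly two eigenvalues with positive real part if $0\le X<X_*$, and none if $X\ge X_*$.
\end{prop}

\begin{proof}
We complexify \eqref{frozen} and look for $u_j$ and $\bar u_j$ as multiples $\xi_j$ and $\eta_j$ of an exponential with exponent $-iK$. This gives
$$R(k)D_j(k+K)\xi_j=b_j\eta_{12},\qquad R(k)D_j(k-K)\eta_j=b_j\xi_{12}.$$
So the eigenvalues are the numbers $-iK$, where $K$ is a root of the real even polynomial of degree eight
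$$\Pi(K)=(1-H(K))\prod_{j=1,2}D_j(k+K)D_j(k-K),\qquad H(K)=\frac{R(k+K)R(k-K)}{R(k)^2}.$$
Since $\ell''(k)>0$, the root $K=0$ is exactly double. We now locate the positive roots.

The polynomial $D_2(p)$ has zeros $k_-<0\le k<k_+$, and $|k_-|=k_++X/(2\gamma)$. Put $K_+=k_+-k$ and $K_-=k-k_-\ge K_+$. The polynomial $D_1(p)$ has real zeros $p_1\le p_2$ only if $X\ge4$. In that case $k_+<p_1\le p_2<X/2$, so that $K_+<p_1-k\le p_2-k<K_-$. The real zeros of $D_0(p)$, if any, lie in $(p_1,p_2)$. Hence the positive zeros of the product in $\Pi$ are not roots of $\Pi$, and we only have to solve $H=1$.

\smallskip
\emph{The interval $K>K_-$.} At $p=k\pm K$ we have $-R=1/|D_2|+\gamma/D_1$, and both $|D_2|$ and $D_1$ are positive with positive derivative in $K$. So $H$ decreases from $+\infty$ to $0$, and there is exactly one root, which is simple.

\smallskip
\emph{The interval $0<K<K_+$.} We claim that $H>1$. This is clear for $X=0$, since $R(p)$ then increases with $|p|$. For $X>0$ put $z=K/k$ and $\zeta=nz$. At $p=k\pm K$ the values of $w$ and $m$ are
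\begin{equation}\label{pm}
w(1\mp\zeta)\quad\text{and}\quad m\,\frac{(1\pm z)^2}{1\mp\zeta},
\end{equation}
and $0<\zeta<1$ because $D_2(k+K)>0$.

Assume first that $g>1$. Then $n>1$ and $z<1$. Since $\dot g>0$, $f$ is a convex function of $\log m$. Together with Bernoulli's inequality $1-\zeta^2\le(1-z^2)^{n^2}$, this gives
$$H\ge(1-z^2)^{2g}(1-\zeta^2)^{-1-g}\ge(1-z^2)^{2g-n^2(1+g)}>1 .$$

Assume next that $g\le1$. The function $F(\xi)=e^{f(\xi^2)/2}$ satisfies $\xi F'=gF$ and $\xi^2F''=(2\dot g-g(1-g))F$. It is therefore convex. Bounding it by its tangent at $\sqrt m$, we get
$$(1\mp\zeta)\sqrt{R(k\pm K)/R(k)}\ \ge\ B_\pm:=(1-g)\sqrt{1\mp\zeta}+g(1\pm z).$$
We expand $B_+B_-$ and use the inequalities
$$\sqrt{1-\zeta^2}\ge1-\zeta^2,\quad\sqrt{1+\zeta}+\sqrt{1-\zeta}\ge2-\zeta^2,\quad\sqrt{1+\zeta}-\sqrt{1-\zeta}\ge\zeta.$$
With $\nu=g/n\in(0,1)$, the result is
$$B_+B_-\ge1-\zeta^2+\zeta^2(1-\nu)(g+\nu)>1-\zeta^2 .$$
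As $B_+>0$, we conclude again that $H>1$.

\smallskip
\emph{The interval $K_+<K<K_-$.} Here $R(k-K)>0$, and $R(k+K)$ can be positive only if $X>4$ and $k+K\in(p_1,p_2)$. At both ends of this subinterval $H\to+\infty$. Let $\mu(X)$ be the minimum of $H$ on it, and $\mu=+\infty$ for $X\le4$. If $\mu\le1$, the subinterval contains two roots counted with multiplicity, and all eight roots of $\Pi$ are real. If $\mu>1$, exactly four roots are real, and there are two in each open half-plane.

It remains to show that $\{\mu\le1\}$ is a half-line. The function $\mu$ is continuous for $X>4$. It tends to $+\infty$ as $X\to4$, and it is nonpositive for $X\ge4\sqrt{\kappa_0}$, where $D_0$ has a real zero. So it suffices to prove that if $\mu(X)=1$, then $\mu<1$ immediately to the right of $X$.

Let $K$ be a minimizer, and $p=k+K$, $q=k-K$. We regard $\log H$ as a function of the three independent variables $(X,m,K)$. Since $m$ increases with $X$ along the profile, it is enough to check that $\partial_X\log H<0$ and $\partial_m\log H<0$. Since $\partial_KH=0$, we may move $K$ as we wish when computing these derivatives. We have $D_0(p)>0>D_1(p)>D_2(p)$ and $D_2(q)>0$, so by \eqref{Lw}
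$$L_w(p)>0>L_w(q).$$

At fixed $m$, $n$ increases with $X$ by \eqref{param}. Keeping $z=K/k$ fixed and using the homogeneity of $R$, we find $\partial_n\log H=zw(L_w(q)-L_w(p))<0$.

At fixed $X$, $k$ increases with $m$. Keeping $p$ fixed, we find $\partial_k\log H=2(\ell'(q)-\ell'(k))$. We first note that $q<0$. Otherwise $\ell'(q)>0$ and $p\le2k<4/X$, so that by \eqref{Lw}
$$p\,\ell'(p)=-2-(2-Xp/2)L_w(p)<0,$$
whereas $\partial_KH=0$ means $\ell'(p)=\ell'(q)$. It follows that $L_k(q)<0<L_k(k)$. Next,
$$D_j(q)=2D_j(k)+2\kappa_jK^2-D_j(p)>2D_j(k),\qquad j=1,2,$$
because $D_1(p)<0$ and $-D_2(p)>(1+\gamma)p^2>2\gamma K^2$. Therefore
$$-L_w(q)<\frac1{2D_1(k)}+\frac1{2D_2(k)}\le\frac1{D_2(k)}\le-L_w(k).$$
Thus $\ell'(q)<\ell'(k)$, which ends the proof.
\end{proof}

\section{Approximate collisions}\label{sec:wkb}

We need an expansion which is uniform up to the line $t=0$. We parametrize a punctured neighbourhood of the origin in $\{t\le0\}$ by
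\begin{equation}\label{polar}
\tau=e^{-\rho}y,\qquad\sigma=\rho e^{-\rho/2}\vt,\qquad y=1-\vt^2,
\end{equation}
with $\rho$ large and $-1\le\vt\le1$. Let $h=1/\rho$ and $\lambda=he^{-\rho/2}$. Then
$$\mathbf T:=\lambda^2\partial_t=\frac{h^2\big(\partial_\rho+(\frac12-h)\vt\partial_\vt\big)}{1-2h\vt^2},\qquad\mathbf S:=\lambda\ds=\frac{h^2(y\partial_\vt-2\vt\partial_\rho)}{1-2h\vt^2}.$$
With the profile of Proposition \ref{prop:profile}, we set
$$\mathsf w_0(\vt)=\frac{w(\vt/\sqrt y)}y,\qquad\mathsf k_0(\vt)=\frac{k(\vt/\sqrt y)}{\sqrt y}.$$
By \eqref{param}, $(\mathsf w_0,\mathsf k_0)\to(4/m_\infty,\pm2)$ as $\vt\to\pm1$. So $D_2(\mathsf w_0,\mathsf k_0)>0$ on all of $[-1,1]$.

\begin{prop}\label{prop:wkb}
There exist $c,\rho_0>0$, a complex neighbourhood $\mathcal V$ of $[-1,1]$, a real function $\theta$ and complex functions $A_1,A_2$ of $(\rho,\vt)$ with the following properties. They are even in $\vt$, holomorphic and bounded on $\{|\arg\rho|<\pi/10,\ |\rho|>\rho_0\}\times\mathcal V$, and $r=A_1-A_2$ is positive for real arguments. If
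$$\Theta=\frac{\rho^3}3+\rho^2\theta,\qquad\Psi^0_j=\lambda e^{i\Theta}A_j,$$
then on this domain $1/r$ is bounded,
$$\mathbf T\Theta=\mathsf w_0+O(h),\qquad\mathbf S\Theta=-\mathsf k_0+O(h),\qquad r^2=R(\mathsf w_0,\mathsf k_0)+O(h),$$
and $e_j:=\lambda e^{-i\Theta}\cE_j(\Psi^0)$ satisfies $|e_j|\le e^{-4c|\rho|^2}$.
\end{prop}

\begin{proof}
\emph{The equations.} Let $I=\int_0^\vt$. We take $A_j=a_j+ia_3$ and $\theta=Iq$, with real unknown $V=(a_1,a_2,a_3,q)$. Setting $\theta_1=1+(\partial_\rho+2h)Iq$, we have
$$\mathsf w:=\mathbf T\Theta=\frac{\theta_1+(\frac12-h)\vt q}{1-2h\vt^2},\qquad\mathsf k:=-\mathbf S\Theta=\frac{2\vt\theta_1-yq}{1-2h\vt^2},$$
$$e_j=i(\mathbf T_1+i\mathsf w)A_j+\kappa_j(\mathbf S-i\mathsf k)(\mathbf S_1-i\mathsf k)A_j-\frac{b_j}r .$$
Here $\mathbf T_1,\mathbf S_1$ are obtained from $\mathbf T,\mathbf S$ by replacing $\partial_\rho$ with $\partial_\rho-\frac12-h$. Any pair $\Psi$ satisfies
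$$2\sum_j\kappa_j\Im(\overline{\Psi_j}\,\cE_j(\Psi))=\partial_t\sum_j\kappa_j|\Psi_j|^2+2\ds\sum_j\kappa_j^2\,\Im(\overline{\Psi_j}\ds\Psi_j).$$
For $\Psi^0$ the right-hand side is $\partial_t(\lambda^2\mathsf N)+\ds(\lambda\mathsf F)$, where
$$\mathsf N=\sum_j\kappa_j|A_j|^2,\qquad\mathsf F=2\sum_j\kappa_j^2\big(\Im(\overline{A_j}\,\mathbf SA_j)-\mathsf k|A_j|^2\big).$$
Writing the form $\lambda^2\mathsf N\,d\sigma-\lambda\mathsf F\,dt$ in the coordinates \eqref{polar}, we see that this expression vanishes if
\begin{equation}\label{action}
(\tfrac12-h)\vt\mathsf N+y\mathsf F=I(\tfrac32+h-\partial_\rho)(\mathsf N-2\vt\mathsf F).
\end{equation}
So it suffices to solve \eqref{action} together with
\begin{equation}\label{three}
\Re e_1=\Re e_2=\Im e_1=0,
\end{equation}
since these equations imply $\Im e_2=0$ when $a_2\neq0$.

\smallskip
\emph{The leading order.} If we drop $h$ and $\partial_\rho$, then \eqref{action}--\eqref{three} becomes a system of the form
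\begin{equation}\label{limit}
\Phi(\vt,V)=I\,\Phi_1(\vt,V),
\end{equation}
in which $\mathsf w=1+\vt q/2$ and $\mathsf k=2\vt-yq$. Equations \eqref{three} are solved by $a_3=0$ and the amplitudes $a_j=-b_j/(D_j\sqrt R)$ of \eqref{helix}. Their Jacobian with respect to $(a_1,a_2,a_3)$ is invertible. Indeed an element of its kernel satisfies $\delta a_3=0$ and $D_j\delta a_j=b_j\delta r/R$, whence $\delta r=-\delta r$.

For these amplitudes $\mathsf N=\gamma L_w$ and $\mathsf F=-\gamma L_k$, and \eqref{action} reads
\begin{equation}\label{qode}
\partial_q\big[L(1+\vt q/2,\,2\vt-yq)\big]=\tfrac32\,I(L_w+2\vt L_k).
\end{equation}
Under the change of variable $X=\vt/\sqrt y$, the derivative of \eqref{qode} is \eqref{profile}. So $q_0=2(\mathsf w_0-1)/\vt$ is a solution, continuous on $[-1,1]$. The derivative of the left-hand side with respect to $q$ equals $y^3\ell''(k)>0$ for $|\vt|<1$. At $\vt=\pm1$ it equals $\frac14(D_1^{-2}+D_2^{-2}-D_0^{-2})>0$. Hence $q_0$ solves a regular analytic differential equation, and it is analytic on $[-1,1]$.

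We obtain a solution $V_0$ of \eqref{limit} which is holomorphic near a closed ellipse centred at $0$ and containing $[-1,1]$ in its interior, and such that $\partial_V\Phi(\vt,V_0)$ is invertible there.

\smallskip
\emph{Formal series.} We use Nagumo norms, as in \cite{CRSS}. Let $1-d(\vt)$ be the gauge function of the ellipse. For $\eps>0$ let $\mathcal B_\eps$ be the Banach algebra of formal series $\phi=\sum\phi_n(\vt)h^n$, with coefficients holomorphic in the open ellipse and real on the real axis, normed by
$$\|\phi\|=\sum_{n\ge0}\frac{\eps^n}{\sqrt{n!}}\,|\phi_n|_n,\qquad|\psi|_n=\sup|\psi|\,d^n .$$
Cauchy's inequality and integration along rays give
$$|\psi'|_{n+1}\le C(n+1)|\psi|_n,\qquad|I\psi|_n\le\frac C{n+1}|\psi|_n .$$
Since $\partial_\rho h^n=-nh^{n+1}$, the operators $h$, $h^2\partial_\vt$, $h^2\partial_\rho$ and $I\partial_\rho=\partial_\rho I$ have norm $O(\eps)$ on $\mathcal B_\eps$. Consequently, on a ball of fixed radius around $V_0$, the system \eqref{action}--\eqref{three} differs from \eqref{limit} by a map whose $C^1$ norm is $O(\eps)$.

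The linearization of \eqref{limit} at $V_0$ is a Volterra equation of the second kind, acting separately on each coefficient. As $d$ decreases along rays, Gronwall's lemma shows that its inverse is bounded for $|\cdot|_n$, uniformly in $n$. For small $\eps$ the contraction principle gives a solution $V=\sum V_nh^n$ with first term $V_0$. By uniqueness $q$ is odd and the $a_j$ are even. On a smaller ellipse we have $|V_n|\le C^{n+1}\sqrt{n!}$.

\smallskip
\emph{Summation.} We use the following classical facts, valid for coefficients in a Banach algebra \cite[Chapter 4]{Ba}. If $\|\phi_n\|\le C^{n+1}\sqrt{n!}$, there is a function $\phi$, holomorphic for small $h$ with $|\arg h|<\pi/8$, such that on closed subsectors
$$\Big\|\phi(h)-\sum_{n<M}\phi_nh^n\Big\|\le C_1^{M+1}\sqrt{M!}\,|h|^M\quad\text{for all }M.$$
Expansions in this sense are compatible with sums, products, inverses and derivatives.

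We apply this to $a_1,a_2,a_3$ and $\theta$, and we symmetrize to keep parity and reality. On a still smaller ellipse $\mathcal V$, the expansion of $e_j$ is then zero. Taking $M$ to be a small multiple of $|h|^{-2}$ gives the bound on $e_j$.
\end{proof}

\section{Exact solutions near the axis}\label{sec:exact}

We return to the variables \eqref{var} and set $X=x/s$. For small $\eps_0$ and large $s_0$, consider the complex domain
$$\mathcal D=\big\{|s|>s_0,\ |\arg s|<\eps_0,\ |\Im X|<\eps_0(1+|\Re X|),\ \log(1+|X|)<|s|^{1/2}\big\}.$$
By \eqref{polar}, we have $\rho=s-\log(1+x^2/\rho^2)$ and $\vt=(x/\rho)(1+x^2/\rho^2)^{-1/2}$. By the contraction principle these relations define holomorphic functions on $\mathcal D$, with $\rho=s+O(\log(2+|X|))$ and $\vt\in\mathcal V$. Moreover $|y|$ is comparable to $\langle X\rangle^{-2}$, where $\langle X\rangle=1+|X|$.

The pair $\Psi^0+\sqrt\tau\,e^{i\Theta}u$ solves \eqref{pair} if and only if
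\begin{equation}\label{equ}
\kappa_j\partial_x^2u_j+i\beta_j\partial_xu_j=-i\partial_su_j+\pi_ju_j+b_j\Big(\frac1{r^0+\overline{u_{12}}}-\frac1{r^0}\Big)-E_j .
\end{equation}
Here $r^0=r/(\rho\sqrt y)$, $E_j=\rho\sqrt y\,e_j$, and
$$\beta_j=\frac x2+2\kappa_j\partial_x\Theta,\qquad\pi_j=\tau\partial_t\Theta+\kappa_j(\partial_x\Theta)^2-i\kappa_j\partial_x^2\Theta+\frac i2 .$$
We have $\partial_x\Theta=\rho\sqrt y\,\mathbf S\Theta$ and $\tau\partial_t\Theta=\rho^2y\,\mathbf T\Theta$. After decreasing $\eps_0$ and increasing $s_0$, Proposition \ref{prop:wkb} gives on $\mathcal D$
\begin{equation}\label{coef}
|\partial_x\Theta|+\frac1{|r^0|}\le\frac{C|s|}{\langle X\rangle},\quad|\partial_x^2\Theta|\le C,\quad|\pi_j|\le C+\frac{C|s|^2}{\langle X\rangle^2},\quad|E_j|\le e^{-3c|s|^2}.
\end{equation}
As $|s|\to\infty$ with $X$ bounded, it also gives
\begin{equation}\label{coeflim}
\beta_j/s\to X/2-2\kappa_jk,\qquad\pi_j/s^2\to D_j(k),\qquad(sr^0)^2\to R(k).
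\end{equation}

\begin{prop}\label{prop:exact}
Equation \eqref{equ} has a smooth solution $u$, even in $x$, on the set where $s$ is large and $|x|\le\exp(3s^{1/3})$. If $(s_1,x)$ belongs to this set, then $u(\cdot,x)$ and $\partial_xu(\cdot,x)$ are holomorphic and bounded by $e^{-cs_1^2}$ on the disc $|s-s_1|\le1$.
\end{prop}

\subsection{Choice of the data on the axis}

We write \eqref{equ} as a first order system for $W=(u,\partial_xu/s)\in\R^8$. In the variables $(s,X)$, for bounded $X$, it takes by \eqref{coeflim} the form
\begin{equation}\label{first}
s^{-2}\partial_XW=\cA(X)W+s^{-2}M\partial_sW+N(s,X,W)+E(s,X).
\end{equation}
Here $M$ is a constant matrix, $|E|\le e^{-3c|s|^2}$ and $N(s,X,0)=0$. On $|W|\le|s|^{-2}$ the Lipschitz constant of $N$ tends to zero as $|s|\to\infty$. Let $\mathcal F\subset\R^8$ be the subspace where the second component $\partial_xu/s$ vanishes. We use the same letter for its complexification.

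\begin{lemma}\label{lem:dich}
Let $X_1>X_*$. There exist $\eps_1,C>0$ and a continuous function $\varphi$ from the rectangle $\mathcal R=[0,X_1]+i[-\eps_1,\eps_1]$ to $[0,c/2]$ such that the following holds. Let $|\arg\omega|\le\eps_1$ and $|\omega|\ge C$. For $F$ continuous on $\mathcal R$ and holomorphic inside, the problem
$$\omega^{-1}W'=\cA(X)W+F,\qquad W(0)\in\mathcal F,$$
has a solution $W=\mathcal G_\omega F$ such that
$$\|W\|_\omega+\|\omega^{-1}W'\|_\omega\le C\|F\|_\omega,\qquad\text{where }\|F\|_\omega=\sup_{\mathcal R}e^{-|\omega|\varphi}|F| .$$
The operator $\mathcal G_\omega$ is linear, holomorphic in $\omega$, and real for real $\omega$.
\end{lemma}

\begin{proof}
This is an exponential dichotomy argument, see \cite{Co}. Let $\eta=c/(4X_1)$. By Proposition \ref{prop:spec} there is $X'\in(0,X_*)$ such that on $[X',X_1]$ all eigenvalues of $\cA$ have real part at most $\eta/2$. There is also $\eta'\in(0,\eta)$ such that on $[0,X']$ two eigenvalues have real part at least $2\eta'$, while the others have nonpositive real part. Let $P(X)$ be the spectral projection associated with the first two. Define $\varphi(0)=0$, $\varphi'=\eta'$ on $[0,X']$, and $\varphi'=\eta$ on $[X',X_1]$.

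The reflection $\mathcal J(u,u')=(u,-u')$ anticommutes with $\cA(0)$, so $P(0)\mathcal JP(0)=0$. We impose the eight real boundary conditions
$$P(X')W(X')=0,\qquad(1-P(0))W(0)=\mathcal JP(0)W(0).$$
They do not depend on $\omega$, and they imply $W(0)=(1+\mathcal J)P(0)W(0)\in\mathcal F$.

Let $\widetilde W=e^{-|\omega|\varphi}W$. On $[0,X']$ we use a smooth basis adapted to $P$. Then $|\omega|^{-1}\widetilde W'$ is the sum of three terms: the block diagonal form of $\cA-\varphi'$ applied to $\widetilde W$, a term $O(\eps_1+|\omega|^{-1})\widetilde W$, and a term $O(\|F\|_\omega)$. One block has its spectrum in the open right half-plane and the other in the open left half-plane. Each has a quadratic Lyapunov function depending smoothly on $X$.

We estimate the first block backward from $X'$, and then the second forward from $0$. On $[X',X_1]$ the whole spectrum of $\cA-\varphi'$ is in the open left half-plane, and we estimate forward from $X'$. Absorbing the small terms, we get $\sup_{[0,X_1]}|\widetilde W|\le C\|F\|_\omega$. The boundary value problem therefore has at most one solution. Hence it has exactly one, which is holomorphic in $\omega$.

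This solution extends to $\mathcal R$. We put $\varphi(X)=\varphi(\Re X)+(1+\sup|\cA|)|\Im X|$ and apply Gronwall's lemma on vertical segments. If $\eps_1$ is small, then $\varphi\le c/2$.
\end{proof}

\begin{lemma}\label{lem:axis}
Let $X_1>X_*$. There are $c'>0$ and a function $W^1(s,X)$, holomorphic for $X\in\mathcal R$ and large $s$ in a sector around the positive axis, and real for real arguments, with the following properties. It satisfies $W^1(s,0)\in\mathcal F$ and $|W^1|\le e^{-2c|s|^2}$, and it solves \eqref{first} up to an error $O(e^{-c'|s|^3})$.
\end{lemma}

\begin{proof}
We iterate on shrinking domains, following Neishtadt \cite{Ne}. Put $\omega=s^2$ and $z=s^3$, so that $s^{-2}\partial_s=3\partial_z$. We may assume $\eps_1<\eps_0$. Let
$$\Sigma_n=z_0+n\Lambda+\{|\arg z|<\eps_1\},$$
where we choose first $\Lambda$ and then $z_0$ large. Define $W_0=0$ and
$$W_{n+1}=\mathcal G_\omega\big(3M\partial_zW_n+N(W_n)+E\big),\qquad d_n=\sup_{z\in\Sigma_n}e^{3c|\omega|}\|W_{n+1}-W_n\|_\omega .$$
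The disc of radius $\Lambda\sin\eps_1$ around a point of $\Sigma_n$ lies in $\Sigma_{n-1}$, and $|\omega|$ varies by at most $1$ on it. By Lemma \ref{lem:dich} and Cauchy's inequality, we obtain inductively $d_0\le C$ and
$$d_n\le\big(C/\Lambda+o(1)\big)d_{n-1}\le d_{n-1}/e,$$
where $o(1)$ refers to $z_0\to\infty$. In particular $|W_{n+1}|\le Ce^{-5c|\omega|/2}$ on $\Sigma_n$, which justifies the use of the Lipschitz bound on $N$. On $\Sigma_n$, the function $W_n$ solves \eqref{first} up to $O(e^{-n})$.

We now combine the $W_n$ into a single holomorphic function. Let $\Sigma'=\{|\arg z|<\eps_1/2,\ \Re z>z_1\}$ with $z_1$ large. There is $\mu>0$ such that $z\in\Sigma_n$ whenever $z\in\Sigma'$ and $n\le2\mu\Re z$. Let $\chi$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The function
$$W^\sharp=\sum_{n\ge0}\chi(n-\mu\Re z)(W_{n+1}-W_n)$$
satisfies $\partial_{\bar z}W^\sharp=O(e^{-\mu\Re z})$ on $\Sigma'$. Therefore
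$$W^1(z)=W^\sharp(z)-\frac1\pi\int_{\Sigma'}\frac{e^{-\mu(z-z')/2}}{z-z'}\,\partial_{\bar z}W^\sharp(z')\,d\Re z'\,d\Im z'$$
is holomorphic. On any unit disc contained in $\Sigma'$, it differs by $O(e^{-\mu\Re z/2})$ from some $W_n$ with $n=\mu\Re z+O(1)$. The same holds for its derivative in $X$ and, by Cauchy's inequality, for its derivative in $z$. The construction preserves reality and the condition at $X=0$. The lemma follows.
\end{proof}

\subsection{Evolution in the space variable}

We need a quantitative form of the abstract Cauchy--Kovalevskaya theorem \cite{Ni}. Consider, for $W\in\R^8$ and $x_1\le x\le x_2$, a system
$$\partial_xW=J(x)W+M(s,x)\partial_sW+N(s,x,W)+E(s,x),$$
where $J(x)$ is real and antisymmetric. We assume that the coefficients and the datum $W(\cdot,x_1)$ are continuous, and holomorphic for $|s-s_1|\le Y$ and $|W|\le\eta$. We also assume that $|N|\le\nu(x)|W|$ there.

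\begin{lemma}\label{lem:CK}
There is an absolute constant $C$ with the following property. Suppose that $C\int\sup_s|M|\,dx\le Y$ and that
$$\delta:=C\Big(\sup_s|W(s,x_1)|+\int\sup_s|E|\,dx\Big)\exp\Big(C\int\nu\,dx\Big)\le\eta .$$
Then there is a solution on $[x_1,x_2]$, holomorphic and bounded by $\delta$ for $|s-s_1|\le Y/4$. Solutions holomorphic in $s$ are determined by their datum.
\end{lemma}

\begin{proof}
For $W=\sum W_n(s-s_1)^n$ let $\|W\|_\varrho=\sum|W_n|\varrho^n$. If $\varrho\le Y/2$, Cauchy's inequalities give $\|M\|_\varrho\le C_0\sup|M|$, and likewise for $E$ and the datum. They also give $\|N(W)\|_\varrho\le C_0\nu\|W\|_\varrho$ when $\|W\|_\varrho\le\eta/C_0$. Let $\varrho(x)=Y/2-C_0\int_{x_1}^x\sup|M|\ge Y/3$.

We project the system on the polynomials in $s-s_1$ of a given degree, which yields an ordinary differential equation. We have $\partial_\varrho\|W\|_\varrho=\|\partial_sW\|_\varrho$, and $J$ does not change the norms $|W_n|$. Hence
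$$\frac d{dx}\|W\|_{\varrho(x)}\le C_0\nu\|W\|_{\varrho(x)}+C_0\sup_s|E| .$$
This bound does not depend on the degree, and Ascoli's theorem provides a solution. The same estimate for the difference of two solutions, on short intervals and smaller discs, gives uniqueness.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exact}]
Let $X_0>X_*$ be a large constant, fixed below. Let $W^1$ be given by Lemma \ref{lem:axis} with $X_1=X_0+1$. We solve \eqref{equ} in the variables $(s,x)$, with datum $W=W^1$ at $x=0$, for $s$ near a large real number $s_1$.

On $0\le x\le X_0s_1$ we apply Lemma \ref{lem:CK} to $W-W^1$, with $Y=4\sqrt{s_1}$, $\eta=s_1^{-3}$ and $J=0$. Note that $x/s\in\mathcal R$. By \eqref{coef} we have $|M|\le C/s_1$ and $\nu\le Cs_1$, and the source is $O(e^{-c's_1^3/2})$. Since $\int\nu=O(s_1^2)$, the solution exists, and $|W|\le2e^{-2c|s|^2}$ for $|s-s_1|\le\sqrt{s_1}$.

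On $X_0s_1\le x\le\exp(4s_1^{1/3})$ we take $Y=\sqrt{s_1}$ and the same $\eta$. If $X_0$ is large, then $|\beta_j|$ is comparable to $x$. We use the unknowns
$$F_j=\frac{i\kappa_j}{\beta_j}\partial_xu_j,\qquad S_j=u_j-F_j .$$
If $B_j$ denotes the right-hand side of \eqref{equ}, the system becomes
$$\partial_xS_j=\frac{(\partial_x\beta_j)F_j-iB_j}{\beta_j},\qquad\partial_xF_j=-\frac{i\beta_j}{\kappa_j}F_j-\frac{(\partial_x\beta_j)F_j-iB_j}{\beta_j}.$$
Let $J(x)$ be the multiplication of $F_j$ by the imaginary number $-i\beta_j(s_1,x)/\kappa_j$. By \eqref{coef} and Cauchy's inequality on a disc of radius comparable to $s_1$, we have $|\beta_j(s,x)-\beta_j(s_1,x)|\le Cs_1^{3/2}/x$. So the system has the required form, with
$$|M|\le\frac Cx,\qquad\nu(x)=C\Big(\frac{s_1^{3/2}}x+\frac{s_1^4}{x^3}\Big),$$
where $C$ does not depend on $X_0$. It follows that
$$\int\sup_s|M|\,dx\le Cs_1^{1/3}=o(Y),\qquad\int\nu\,dx\le Cs_1^{11/6}+\frac{Cs_1^2}{X_0^2}.$$
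We fix $X_0$ so large that the exponential factor in Lemma \ref{lem:CK} is at most $e^{cs_1^2/2}$ for large $s_1$. This gives a solution with the announced bounds.

The solutions obtained for different $s_1$ have the same datum on $x=0$, so they agree by uniqueness. Since $\partial_xu(s,0)=0$, the even extension of $u$ solves \eqref{equ}. The equation shows that it is smooth.
\end{proof}

\section{Collisions on the whole line}\label{sec:line}

All functions below are even in $\sigma$, and we write the formulas for $\sigma>0$. We fix $\chi:\R\to[0,1]$ in the Gevrey class of order $2$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. We set
$$x_0(s)=\exp(s^{1/3}),\qquad\Omega=\{0<\tau\le\tau_0,\ x\ge x_0(s)\},\qquad\us=\min(\sigma,1).$$
A small $\sigma_0>0$ is fixed first, and then $\tau_0$ is taken small enough.

\subsection{Matching with the straight pair}

For $\sigma\le\sigma_0$ we define
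$$\Psi^1=\Psi^0+\chi(s^{-1/3}\log x)\sqrt\tau\,e^{i\Theta}u .$$
Near $\{\sigma_0\le\sigma\le2\sigma_0\}$ the pair $\Psi^0$ is analytic up to $t=0$, and $\Psi^0_{12}$ does not vanish. For $\sigma\ge\sigma_0$ we put, with $\chi_1=\chi(\sigma/\sigma_0)$ and continuous determinations of the logarithms,
$$\Psi^1_2=\chi_1\Psi_2^0+(1-\chi_1)z_2,\qquad\log\Psi^1_{12}=\chi_1\log\Psi^0_{12}+(1-\chi_1)\log z_{12}.$$
For $\tau\le\tau_0$, the error $\cE(\Psi^1)$ is supported in $\Omega\cap\{\sigma\le2\sigma_0\}$.

Let $Z=-\tau\partial_\tau-\frac12\sigma\ds$ be the derivative $\partial_s$ at fixed $x$. For $1\le\varrho\le2$ we define the pointwise quantity
$$[v]_\varrho=\sum_{l\ge0}\frac{\varrho^l}{(l!)^{10}}|Z^lv| .$$
It satisfies
\begin{equation}\label{gev}
[v\tilde v]_\varrho\le[v]_\varrho[\tilde v]_\varrho,\qquad[Zv]_{\varrho'}\le C(\varrho-\varrho')^{-10}[v]_\varrho\quad(\varrho'<\varrho).
\end{equation}

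\begin{lemma}\label{lem:back}
On $\Omega$ we have, for all $j,N\in\mathbb N$ and with constants independent of $\tau_0$,
$$[\ds^j\cE(\Psi^1)]_2\le C_{j,N}\,\us^N,\qquad\Big[\ds^j\frac1{\Psi^1_{12}}\Big]_2\le C_j\,\us^{-j-2},\qquad\Big[\frac1{\Psi^1_{12}}\Big]_2\le\frac{Cx_0^{1/4}}{\us}.$$
\end{lemma}

\begin{proof}
For $\sigma\ge\sigma_0$, the functions involved are uniformly of Gevrey order $2$, and they do not depend on $\sigma\ge2\sigma_0$. The bounds follow.

Let $\sigma\le\sigma_0$. On $\Omega$ we have $\vt\ge1/2$ and $\rho\le s$, and $\lambda$ is comparable to $\sigma/\rho^2$. In the coordinates $(\rho,\vt)$ the field $Z$ has bounded holomorphic coefficients. Its flow during a complex time of modulus $\rho^{-2}$ therefore changes $\Theta$ by $O(1)$. By Proposition \ref{prop:wkb} and Cauchy's inequalities,
$$|Z^l\ds^j(1/\Psi^0_{12})|\le C_j\lambda^{-1-j}\rho^{2l}\,l!.$$
The same bound holds for $\cE(\Psi^0)$ with an additional factor $e^{-c\rho^2}$. Summing over $l$ produces the factor $\sum(2\rho^2)^l/(l!)^9\le\exp(C\rho^{2/9})$. Even after multiplication by a power of $\rho$, this factor is $O(\sigma^{-1})$ and $O(x_0^{1/4})$. This proves the lemma with $\Psi^0$ in place of $\Psi^1$.

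Finally, equation \eqref{equ} expresses the higher derivatives of $u$ in $x$ through derivatives in $s$ of $u$ and $\partial_xu$. So Proposition \ref{prop:exact} gives $[\ds^j(\Psi^1-\Psi^0)]_2\le C_je^{-cs^2/2}$, and likewise for the time derivative. Since $\sigma\ge e^{-s/2}$ on $\Omega$, these quantities are $O(\sigma^N)$ for all $N$.
\end{proof}

\subsection{Removal of the error}

\begin{prop}\label{prop:out}
If $\tau_0$ is small, there is a pair $v$ supported in $\Omega$, continuous up to $t=0$, such that $\us^{-N}\ds^jv$ is bounded in $L^2\cap L^\infty(\R)$ uniformly in $\tau$ for all $j,N$, and such that for all $j$
$$\int_0^\tau\|\cE(\Psi^1+v)\|_{H^j}\,d\tau'=o(e^{-s^4})\quad\text{as }\tau\to0 .$$
Moreover $|v_{12}|\le\frac12|\Psi^1_{12}|$.
\end{prop}

We again solve from the axis outward. The use of Gevrey regularity to solve the Schr\"odinger equation in the space direction is familiar in control theory, see \cite{MRR}. Here we use a parametrix adapted to the scaling. It carries slow waves forward in time along the lines $\sigma=\mathrm{const}$, and fast waves backward in time along the rays $\sigma/\tau=\mathrm{const}$. Neither family enters the region $x<x_0(s)$.

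\begin{proof}
\emph{The parametrix.} We drop the index $j$ of the filament. For $f$ supported in $\Omega$, regarded as a function of $(\tau,\sigma)$, we set $G=G_++G_-$, where
\begin{align*}
G_+f&=-i\int_\tau^\infty f(\tau',\sigma)\frac{d\tau'}{\tau'},\\
G_-f&=i\int_0^\tau\sqrt{\frac{\tau'}\tau}\,\exp\Big(-\frac{i\sigma^2(\tau-\tau')}{4\kappa\tau^2}\Big)f\Big(\tau',\frac{\sigma\tau'}\tau\Big)\frac{d\tau'}{\tau'} .
\end{align*}
These operators commute with $Z$. For $\tau\le\tau_0$ the functions $G_\pm f$ are supported in $\Omega$, because $\sqrt\tau\,x_0$ increases and $x_0$ decreases with $\tau$. They satisfy
\begin{equation}\label{transport}
\begin{split}
x\partial_xG_+f&=-2ZG_+f-2if,\\
x\partial_xG_-f&=\Big(2Z-1-\frac{ix^2}{2\kappa}\Big)G_-f+2if .
\end{split}
\end{equation}
We have $\tau(i\partial_t+\kappa\ds^2)=iZ+\frac i2x\partial_x+\kappa\partial_x^2$. Applying \eqref{transport} twice, we find
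\begin{equation}\label{parametrix}
\tau(i\partial_t+\kappa\ds^2)Gf=f+\mathcal Kf,
\end{equation}
$$\mathcal Kf=\frac\kappa{x^2}\Big(2Z(2Z+1)G_+f+(2Z-1)(2Z-2)G_-f+2i(4Z-1)f\Big).$$

The operator $G_+$ commutes with $\ds$. The operator $G_-$ commutes with multiplication by $\sigma/\tau$, and $G_-(x\partial_x-2Z+1+ix^2/2\kappa)=2i$. We apply the last identity to $f/\sigma$ and use \eqref{transport} to get
\begin{equation}\label{commut}
\ds G_-f=G_-\ds f+\sigma^{-1}(2Z-1)G_-f-G_-\big(\sigma^{-1}(2Z+1)f\big).
\end{equation}
Finally, since $\us$ is nondecreasing, we have for every $N\ge0$
\begin{equation}\label{Gbound}
\sup_\tau\big\|\us^{-N}[G_\pm f]_\varrho\big\|_{L^2\cap L^\infty}\le\|f\|_{\varrho,N}:=\int_0^{\tau_0}\big\|\us^{-N}[f]_\varrho\big\|_{L^2\cap L^\infty}\frac{d\tau}\tau .
\end{equation}

\smallskip
\emph{The iteration.} Let $\chi_0=\chi(2\tau/\tau_0)$. Note that $[\chi_0]_2$ is bounded independently of $\tau_0$. Define
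$$\mathcal N_j(v)=\frac{b_j}{\overline{\Psi^1_{12}}+\overline{v_{12}}}-\frac{b_j}{\overline{\Psi^1_{12}}},\qquad\mathcal Tf=\chi_0\big(\tau\mathcal N(Gf)-\mathcal Kf\big).$$
We start from $f_0=-\chi_0\tau\cE(\Psi^1)$. With $f^n=f_0+\dots+f_n$ and $f^{-1}=0$, we set for $n\ge1$
$$\Delta_n=\mathcal Tf^{n-1}-\mathcal Tf^{n-2},\qquad f_n=\big(1-\chi(x/n^{50})\big)\Delta_n .$$
The last cut-off commutes with $Z$. Let $\varrho_n=1+1/(n+1)$.

By Lemma \ref{lem:back}, $\|f_0\|_{2,N}\le C_N\tau_0$. Suppose that $[v]_\varrho$ and $[\tilde v]_\varrho$ are bounded by a small multiple of $\us^2$. Expanding $\mathcal N$ in a geometric series, we get on $\Omega$
$$\tau[\mathcal N(v)-\mathcal N(\tilde v)]_\varrho\le C\tau\us^{-2}x_0^{1/2}[v-\tilde v]_\varrho\le C(x_0^{-3/2}+\tau x_0^{1/2})[v-\tilde v]_\varrho .$$
The integral of the last coefficient against $d\tau/\tau$ over $(0,\tau_0)$ tends to zero with $\tau_0$.

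In $\mathcal Kf_{n-1}$, the two derivatives $Z$ cost a factor $Cn^{40}$ when we pass from $\varrho_{n-1}$ to $\varrho_n$, by \eqref{gev}. On the support of $f_n$ we have $x^{-2}\le n^{-50}x_0^{-1}$. Both the supremum and the integral of $x_0^{-1}$ tend to zero with $\tau_0$.

Thus, if $\tau_0$ is small enough, \eqref{Gbound} gives by induction on $n$
$$\|f_n\|_{\varrho_n,N}\le\tfrac14\|f_{n-1}\|_{\varrho_{n-1},N}$$
for all $N$ at once. The case $N=2$ provides the smallness of $\us^{-2}[Gf^n]_{\varrho_n}$ that was used above.

\smallskip
\emph{Derivatives in $\sigma$.} We claim that for all $j,N$ and all $\beta\in(\frac12,1)$,
\begin{equation}\label{geom}
\|\ds^jf_n\|_{\varrho_n,N}+\|\ds^j\Delta_n\|_{\varrho_n,N}\le C_{j,N,\beta}\,\beta^n .
\end{equation}
We argue by induction on $j$, and put $d_n=\|\ds^jf_n\|_{\varrho_n,N}$. We differentiate the definition of $f_n$, using \eqref{commut}, Lemma \ref{lem:back} and $\ds Z=(Z-\frac12)\ds$.

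The terms in which all $j$ derivatives fall on the increment $f_{n-1}$ are estimated as before. They contribute at most $(\frac14+C_jn^{-10})d_{n-1}$. In each of the other terms, $f_{n-1}$ carries fewer than $j$ derivatives in $\sigma$, at the price of a bounded number of factors $Z$ and $\us^{-1}$. These factors cost a power of $n$ and a larger value of $N$. At most one other factor, coming from $f^{n-1}$ or $f^{n-2}$, carries $j$ derivatives. By the induction hypothesis, used with a smaller $\beta$, we obtain for large $n$
$$d_n\le\tfrac12d_{n-1}+C\beta^n\Big(1+\sum_{l<n}d_l\Big).$$
Hence $\sum d_n<\infty$, and then $d_n\le C\beta^n$. The estimate for $\Delta_n$ is the same up to a power of $n$. This proves \eqref{geom}.

\smallskip
\emph{The remaining error.} Let $f=\sum f_n$ and $v=Gf$. The bounds on $v$ follow from \eqref{commut}, \eqref{Gbound} and \eqref{geom}. As $\tau\to0$, $G_+f$ converges uniformly and $G_-f$ tends to zero uniformly. For $\tau\le\tau_0/2$, \eqref{parametrix} gives
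$$\tau\cE(\Psi^1+v)=f-f_0-\mathcal Tf=-\sum_{n\ge1}\chi(x/n^{50})\Delta_n .$$
Since $\Delta_n$ is supported in $\Omega$, only the indices with $2n^{50}\ge x_0(s)$ contribute on $(0,\tau)$. By \eqref{geom}, the integral in the statement is at most $C_j\exp(-c''x_0(s)^{1/50})$ for some $c''>0$. This is $o(e^{-s^4})$.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm}}

Let $\Psi^2=\Psi^1+v$. Near the origin, $\Psi^2-\Psi^0$ and its derivatives in $\sigma$ are $O(\lambda^N)$ for every $N$. Since $\lambda\ge\sqrt\tau/s$, we have on the whole line
$$|\Psi^2_{12}|\ge\frac{\sqrt\tau}{Cs},\qquad|\ds^l\Psi^2|\le C_l\Big(\frac s{\sqrt\tau}\Big)^{l-1}\quad(l\ge1).$$
We look for $\Psi=\Psi^2+\psi$, where
$$\psi_j(t)=i\int_t^0e^{i\kappa_j(t-t')\ds^2}\Big(\frac{b_j}{\overline{\Psi^2_{12}}+\overline{\psi_{12}}}-\frac{b_j}{\overline{\Psi^2_{12}}}-\cE_j(\Psi^2)\Big)(t')\,dt' .$$
Fix $m\ge1$ and consider the ball of continuous $H^m$ valued functions on $(-T_m,0)$ such that
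$$\|\psi(t)\|_{(m,\tau)}:=\sum_{l\le m}\tau^{l-m}\|\ds^l\psi(t)\|_{L^2}\le e^{-s^4}.$$
These norms are preserved by the free flow and are nonincreasing in $\tau$. On this ball, the difference of the two fractions is Lipschitz in $\psi(t)$ for $\|\cdot\|_{(m,\tau)}$, with constant $C_ms^2/\tau$. Moreover
$$\int_s^\infty s'^2e^{-s'^4}ds'\le\frac{e^{-s^4}}{4s}.$$
By the bound at the end of the proof of Proposition \ref{prop:out}, the source term contributes at most $C_m\tau^{-m}\exp(-c''x_0^{1/50})=o(e^{-s^4})$. So for small $T_m$ the equation has a unique solution in the ball.

The ball for $m$ is contained in the ball for $1$, so these solutions coincide near $t=0$. Regularity propagates as long as the filaments are separated. Hence we obtain a solution of \eqref{pair} on some interval $[-T,0)$, with $\Psi_j-z_j\in C([-T,0),H^m)$ for all $m$.

Away from the origin, $\Psi$ is continuous up to $t=0$, its slopes are bounded and $|\Psi_{12}|$ is bounded below, provided $T$ is small. Near the origin, $\Psi-\Psi^0$ and $\ds(\Psi-\Psi^0)$ are $O(\lambda^2)$, and $\ds\Psi^0_j=e^{i\Theta}(\mathbf S_1-i\mathsf k)A_j$ is bounded. By Proposition \ref{prop:wkb},
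$$\Psi_{12}=\lambda e^{i\Theta}\sqrt{R(\mathsf w_0,\mathsf k_0)}\,\big(1+O(1/\rho)\big).$$
This proves (i).

For $\tau>0$ we have $\lambda^2R(\mathsf w_0,\mathsf k_0)=\tau R(w,k)/\rho^2$. We also have $R(w,k)\ge1-\gamma$ and $\rho\le s$, with equality in both at $\sigma=0$. So $\inf_\sigma|\Psi_{12}|\sim\sqrt{(1-\gamma)\tau}/s$. Undoing the normalization of Section \S\ref{sec:main} gives (ii).

Finally, at $t=0$ we have $\vt=\pm1$, $\lambda=|\sigma|/\rho^2$, $\rho\sim2|\log|\sigma||$ and $\Theta\sim\rho^3/3$. This gives (iii) and completes the proof. \qed

\end{document}
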